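# Recovering the length and the trajectory of a rectifiable path from product forms of its signature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the iterated integrals of a path of finite length in a real Banach space. Their coordinates are the normalizing constants of signed functions of product form on the simplex $\triangle_n=\{0\le t_1\le\dots\le t_n\le1\}$. We show that for a tree-reduced path the largest of these constants, multiplied by $n!$, has an $n$-th root which converges to the length. This proves the length conjecture of Hambly–Lyons and Chang–Lyons–Ni with no regularity assumption, in every Banach space and for every reasonable tensor norm. We then embed a nearly optimal product form in an additive exponential model, and show that its log-normalizing function recovers the path with an explicit uniform error bound.

## 1. Introduction

In this paper, we recover a path from integrals of product form on the simplex $\triangle_n$. Let $\gamma:[0,1]\to V$ be a continuous path of finite length $L>0$ in a real Banach space. Its signature is the sequence of tensors:
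$$
S_n=\int_{\triangle_n}d\gamma(t_1)\otimes\dots\otimes d\gamma(t_n),\qquad n\ge1.
$$
Extending the work of Chen [9], Hambly and Lyons [12] proved that the signature determines a path in $\mathbb R^d$ up to its tree-like pieces, that is, excursions which retrace themselves completely. See [4] for Banach spaces and rough paths. A path without such pieces is called tree-reduced.

The triangle inequality gives $n!\|S_n\|\le L^n$. The *length conjecture* asserts that for every tree-reduced path:
$$
\lim_{n\to\infty}\big(n!\,\|S_n\|\big)^{1/n}=L. \tag{1.1}
$$
It originates in [12]. Chang, Lyons and Ni [8] formulated it for Banach spaces and arbitrary reasonable tensor algebra norms. They showed that $n!\|S_n\|$ is supermultiplicative. Together with the non-vanishing theorem of Boedihardjo and Geng [2], this shows that the limit exists and is positive.

The value of the limit was known in special cases. In Euclidean space, these include paths with a continuous unit tangent and piecewise linear paths, see [12], [14], [15]. Monotone paths with the $\ell^1$ norm present no cancellation at all. The result closest to ours, among those known to us, is [3]. It proves (1.1) for the projective norm and for planar paths whose tangent satisfies a local bound on its angle.

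A related question of [12] is how to reconstruct the path. Explicit procedures are given in [14] for piecewise linear paths, in [15] for $C^1$ paths and in [7] for monotone paths; see also the insertion method of [10]. The procedure of [11] applies to general rough paths and uses the entire signature.

We prove (1.1) in full generality, and deduce explicit reconstruction formulas for all tree-reduced paths of finite length.

A related setting appears in the work of Butucea, Delmas, Dutfoy and Fischer [6] on densities of product form on the same simplex. Their idea is to treat a product form as a member of an additive exponential family, whose behaviour is decided by univariate quantities. When the right member is unknown, they adapt by convex aggregation. We borrow their additive exponential model for the reconstruction. Our product forms are the functions:
$$
\prod_{j=1}^n (w_j\circ\gamma)'(t_j)\,\mathbf 1_{\triangle_n}(t),\qquad w_j\in V^*,
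$$
whose integrals are the coordinates of $S_n$.

The best $w_j$ depend on the unknown tangent. We therefore aggregate $J$ candidates on blocks of $K$ consecutive coordinates, averaging the products themselves where [6] averages logarithms. The growth rate of the resulting integrals is governed by a univariate integral, and the aggregation costs a factor $J^{-1/K}$. To reconstruct $\gamma$, we tilt a product form by $\exp(\sum_j\theta_j(\gamma(t_j)))$ and control the log-normalizing function through the one-dimensional marginals of the simplex. The Jacobi basis of [6] is not needed.

The main difficulty is that our product forms change sign, whereas the arguments of [6] rest on positivity. We rely on the subharmonicity of log-normalizing constants in a complex parameter. This reduces the lower bound to a single aggregate, which is given by the hyperbolic development of [12]. For this aggregate, we combine Bernstein's inequality with the additivity of the exponential type to show that the growth rate is a height function of the path.

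Developments were treated as entire functions in [13]. The use of a valuation to pass from hyperbolic space to a tree goes back to [17]. Formulas expressing an exponential type as an integral are classical for canonical systems, see [5].

Section 2 fixes the notation. The length formula is stated in Section 3 and the reconstruction in Section 4, followed by examples in Section 5. Section 6 collects two lemmas on growth rates. Sections 7, 8 and 9 contain the proofs.

## 2. Notation

Let $I=[0,1]$ and let $B^*$ be the closed unit ball of the dual $V^*$. The signature is invariant under translation and reparametrization. We thus assume that $\gamma(0)=0$ and that $\gamma$ has length $L(t-s)$ on each interval $[s,t]$. For $\phi\in V^*$, the function $\phi\circ\gamma$ is Lipschitz. We write $\dot\gamma_\phi$ for a version of its derivative bounded by $L\|\phi\|$.

**Definition 2.1.** The path $\gamma$ is *tree-like* on $[s,t]$, with $s<t$, if there is a continuous function $h:[s,t]\to[0,\infty)$ such that $h(s)=h(t)=0$ and, for $s\le u\le v\le t$:
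$$
h(u)=h(v)=\min_{[u,v]}h\quad\Longrightarrow\quad\gamma(u)=\gamma(v).
$$
It is *tree-reduced* if it is tree-like on no interval.

*Remark 2.2.* A tree-like piece factors through a loop in the real tree coded by $h$. Its signature is then trivial by Theorem 1.1 of [4], so deleting it does not change the signature of $\gamma$. Hence $\gamma$ is tree-reduced if it has minimal length among the paths with its signature, or if the signatures of the restrictions $\gamma|_{[0,t]}$ are distinct. These are the other usual definitions.

We say that a norm on $V^{\otimes n}$ is *admissible* if, for all $v_j\in V$, $w_j\in B^*$ and $S\in V^{\otimes n}$:
$$
\|v_1\otimes\dots\otimes v_n\|\le\prod_j\|v_j\|\qquad\text{and}\qquad|(w_1\otimes\dots\otimes w_n)(S)|\le\|S\|.
$$
The tensor $S_n$ is taken in the corresponding completion. All reasonable tensor algebra norms are admissible. This includes the projective and injective norms, and the Hilbert–Schmidt norm when $V$ is a Hilbert space.

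For $w=(w_1,\dots,w_n)\in(B^*)^n$, we set:
$$
Z_n(w)=n!\int_{\triangle_n}\prod_{j=1}^n\dot\gamma_{w_j}(t_j)\,dt,\qquad N_n=\sup_{w\in(B^*)^n}|Z_n(w)|.
$$
Since $Z_n(w)=n!\,(w_1\otimes\dots\otimes w_n)(S_n)$, every admissible norm satisfies:
$$
N_n\le n!\,\|S_n\|\le L^n. \tag{2.1}
$$
Finally, $q_j$ denotes the $j$-th marginal of the uniform probability on $\triangle_n$. It is the Beta$(j,n+1-j)$ distribution, with mean $\tau_j=j/(n+1)$.

## 3. Length from product forms

Our main result states that a single product form captures the whole length on the exponential scale. It is proved in Section 8.

**Theorem 3.1.** *Let $\gamma$ be a tree-reduced path of finite length $L>0$ in a real Banach space. Then:*
$$
\lim_{n\to\infty}N_n^{1/n}=L.
$$
*In particular, (1.1) holds for every sequence of admissible norms.*

For the maximum norm on $\mathbb R^d$, the supremum defining $N_n$ is attained at coordinate functionals, by multilinearity. This gives a statement about the largest scalar iterated integral.

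**Corollary 3.2.** *For a tree-reduced path $\gamma=(\gamma^1,\dots,\gamma^d)$ of finite length in $\mathbb R^d$, we have:*
$$
\lim_{n\to\infty}\ \max_{a_1,\dots,a_n}\left|n!\int_{\triangle_n}d\gamma^{a_1}(t_1)\cdots d\gamma^{a_n}(t_n)\right|^{1/n}=\int_I\max_{a}|(\gamma^a)'|.
$$

*Remark 3.3.* By [12], every path of finite length in $\mathbb R^d$ has the same signature as a reduced path, which is either constant or tree-reduced. For an arbitrary path, the limit in (1.1) is therefore the length of its reduction.

## 4. Reconstruction by an additive exponential model

Fix $w\in(B^*)^n$ with $Z_n(w)\ne0$. For $\theta=(\theta_1,\dots,\theta_n)$, with each $\theta_j$ in the complexification of $V^*$, we define:
$$
Z_n(w,\theta)=n!\int_{\triangle_n}\exp\Big(\sum_{j=1}^n\theta_j(\gamma(t_j))\Big)\prod_{j=1}^n\dot\gamma_{w_j}(t_j)\,dt.
$$
The log-normalizing function of the model is, for real $\theta\in(V^*)^n$:
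$$
\psi(\theta)=\sup_{\xi\in(V^*)^n}\log|Z_n(w,\theta+\mathrm i\xi)|.
$$
If the product form is nonnegative, the supremum is attained at $\xi=0$ and we have an additive exponential family as in [6]. In general, the supremum restores the convexity that is lost through changes of sign.

**Lemma 4.1.** *With $\Theta_j=\theta_j+\dots+\theta_n$, we have the absolutely convergent expansion:*
$$
Z_n(w,\theta)=n!\sum_{k_1,\dots,k_n\ge0}\big(\Theta_1^{\otimes k_1}\otimes w_1\otimes\dots\otimes\Theta_n^{\otimes k_n}\otimes w_n\big)(S_{n+k_1+\dots+k_n}). \tag{4.1}
$$
*Thus $\psi$ depends on $\gamma$ only through its signature. Moreover, $\psi$ is finite, convex and continuous.*

Consequently, $\psi$ has a subgradient at $0$. This is an element $(\hat\gamma_1,\dots,\hat\gamma_n)$ of $(V^{**})^n$ such that:
$$
\psi(\theta)\ge\psi(0)+\sum_{j=1}^n\hat\gamma_j(\theta_j)\qquad\text{for all }\theta\in(V^*)^n. \tag{4.2}
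$$
We take it as our estimator of the path, viewing $V$ as a subspace of $V^{**}$. Its accuracy is expressed through:
$$
D_n(w)=\log\big(2L^n/|Z_n(w)|\big).
$$
For a nonnegative product form, $D_n(w)$ bounds the Kullback–Leibler divergence of the normalized form from the uniform density on $\triangle_n$.

**Theorem 4.2.** *Every solution of (4.2) satisfies:*
$$
\max_{1\le j\le n}\|\hat\gamma_j-\gamma(\tau_j)\|\le L\sqrt{\frac{D_n(w)}{2n}}. \tag{4.3}
$$
*If $\gamma$ is tree-reduced and $w=w^n$ is chosen with $|Z_n(w^n)|\ge N_n/2$, then $D_n(w^n)=o(n)$. In this case the right hand side of (4.3) tends to $0$.*

This estimator requires no knowledge of the length or of the regularity of $\gamma$. If a bound $R\ge L$ is available, finitely many levels of the signature suffice. For $\phi\in B^*$ and $1\le j\le n$, set $b=\frac12+\frac1{2R}\,\phi\circ\gamma$ and, for $0\le k\le n$:
$$
c_k=n!\int_{\triangle_n}\binom nk b(t_j)^k(1-b(t_j))^{n-k}\prod_{l=1}^n\dot\gamma_{w_l}(t_l)\,dt.
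$$

**Proposition 4.3.** *Each $c_k$ is a linear function of $S_n,\dots,S_{2n}$. If $\hat k$ maximizes $|c_k|$, then:*
$$
\left|R\Big(\frac{2\hat k}{n}-1\Big)-\phi(\gamma(\tau_j))\right|\le R\sqrt{\frac{5\,(D_n(w)+\log(n+1))}{2n}}.
$$

The results of this section are proved in Section 9.

## 5. Examples

**A tangent which reverses in every interval.** Partition $I$ into measurable sets $E_1,E_2,E_3$, each of positive measure in every interval. Let $\gamma'$ equal $(1,0)$, $(-1,0)$ and $(0,1)$ on these sets respectively. The second coordinate of $\gamma$ is strictly increasing, so $\gamma$ is injective and hence tree-reduced. Its tangent takes two opposite values in every interval. The limit in Corollary 3.2 equals $1$.

**Two segments.** Let $\gamma$ follow $u/2$ and then $v/2$, where $u,v$ are Euclidean unit vectors with $v\ne-u$. Then $N_n^{1/n}\to1$. For fixed $n$, however, $N_n\to0$ as $v\to-u$, since $S_n$ is a polynomial in $(u,v)$ which vanishes at $v=-u$. The convergence in Theorem 3.1 is therefore not uniform in the path.

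**A smooth path.** Let $V$ be a Hilbert space, let $L=1$ and let $\gamma'$ be $\kappa$-Lipschitz, with $\kappa>0$. For $w_j=\gamma'(j/n)$, we have:
$$
\dot\gamma_{w_j}(t)\ge1-\kappa^2(t-j/n)^2/2.
$$
Under the uniform probability on $\triangle_n$, the variable $\Delta=\max_j|t_j-j/n|$ satisfies the Dvoretzky–Kiefer–Wolfowitz bound $\mathbb P(\Delta>\delta)\le2e^{-2n\delta^2}$. For large $n$, the product form is at least $(1-\kappa^2/(2n))^n$ when $\Delta\le n^{-1/2}$. It is nonnegative when $\Delta\le1/\kappa$, and it is always at least $-1$. Hence $\liminf N_n>0$, and the error in Theorem 4.2 is $O(n^{-1/2})$.

## 6. Appendix: exponential growth rates

### 6.1. Entire functions

Let $\mathcal E$ be the set of even entire functions $F$ such that $F\ge1$ on $\mathbb R$ and $|F(\zeta)|\le e^{c|\operatorname{Re}\zeta|}$ on $\mathbb C$, for some $c\ge0$. This set is stable under products. For $F\in\mathcal E$, we define:
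$$
\sigma(F)=\limsup_{\lambda\to+\infty}\lambda^{-1}\log F(\lambda)\in[0,c].
$$
We use three classical theorems, stated here for the right half-plane.

- **Phragmén–Lindelöf** ([1], Theorem 6.2.4). Let $F$ be entire of exponential type, with $|F|\le1$ on $\mathrm i\mathbb R$ and $\limsup_{\lambda\to+\infty}\lambda^{-1}\log|F(\lambda)|\le\sigma$. Then $|F(\zeta)|\le e^{\sigma\operatorname{Re}\zeta}$ for $\operatorname{Re}\zeta\ge0$.
- **Bernstein** ([1], Theorem 11.1.2). If $F$ is entire of exponential type at most $\sigma$ and bounded on $\mathrm i\mathbb R$, then $\sup_{\mathrm i\mathbb R}|F'|\le\sigma\sup_{\mathrm i\mathbb R}|F|$.
- **Mean type** ([5], Theorem 10). Let $F\not\equiv0$ be holomorphic on the right half-plane, and a quotient of two bounded holomorphic functions there. Then:
$$
\limsup_{\lambda\to+\infty}\frac{\log|F(\lambda)|}{\lambda}=\lim_{r\to\infty}\frac{2}{\pi r}\int_{-\pi/2}^{\pi/2}\log|F(re^{\mathrm i\alpha})|\cos\alpha\,d\alpha. \tag{6.1}
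$$

**Lemma 6.1.**

*(i) For $F\in\mathcal E$, we have $|F''(0)|\le\sigma(F)^2$.*

*(ii) For $F_1,\dots,F_m\in\mathcal E$, there is a sequence of values $\lambda\to+\infty$ along which $\lambda^{-1}\log F_k(\lambda)\to\sigma(F_k)$ for all $k$ simultaneously.*

*Proof.* By the Phragmén–Lindelöf theorem and evenness, $F$ has exponential type at most $\sigma(F)$. Applying Bernstein's inequality twice gives (i).

Every $F\in\mathcal E$ is the quotient of $e^{-c\zeta}F(\zeta)$ by $e^{-c\zeta}$, so (6.1) applies. Its right hand side is additive under products. Hence $\sigma(F_1\cdots F_m)=\sum_k\sigma(F_k)$. Choose a sequence which realizes the upper limit for the product. Along it, each term $\lambda^{-1}\log F_k(\lambda)$ has upper limit at most $\sigma(F_k)$, and the sum of these terms converges to $\sum_k\sigma(F_k)$. Each term must then converge to $\sigma(F_k)$. ∎

### 6.2. Linear equations with a large parameter

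The next lemma bounds the growth of an ordered exponential by a univariate integral.

**Lemma 6.2.** *Let $E\neq\{0\}$ be a complex Banach space, and let $B:I\to\mathcal L(E)$ be bounded and Bochner measurable. Let $g\in L^1(I)$ be such that the spectrum of $B(t)$ lies in $\{\operatorname{Re}\mu\le g(t)\}$ for a.e. $t$. Then the solution of $Y_\lambda'=\lambda BY_\lambda$, $Y_\lambda(0)=\mathrm{Id}$, satisfies:*
$$
\limsup_{\lambda\to+\infty}\lambda^{-1}\log\|Y_\lambda(1)\|\le\int_I g.
$$

*Proof.* Set $f(t)=\limsup_\lambda\lambda^{-1}\log\|Y_\lambda(t)\|$. Gronwall's lemma, applied forward and backward in time, gives:
$$
\big|\log\|Y_\lambda(t)\|-\log\|Y_\lambda(s)\|\big|\le\lambda\|B\|_\infty|t-s|.
$$
Thus $f$ is Lipschitz, with $f(0)=0$. Moreover, $f$ does not change if the norm of $E$ is replaced by an equivalent one.

Let $t<1$ be a Lebesgue point of $B$ at which $f$ is differentiable and the spectral bound holds. Let $\beta>g(t)$. The spectral radius of $e^{B(t)}$ is less than $e^\beta$. Therefore:
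$$
|y|_*=\sup_{r\ge0}e^{-\beta r}|e^{rB(t)}y|
$$
is an equivalent norm on $E$, for which $\|e^{rB(t)}\|_*\le e^{\beta r}$ when $r\ge0$. Duhamel's formula and Gronwall's lemma give, for small $\delta>0$:
$$
\|Y_\lambda(t+\delta)\|_*\le\|Y_\lambda(t)\|_*\exp\Big(\lambda\beta\delta+\lambda\int_t^{t+\delta}\|B(s)-B(t)\|_*\,ds\Big).
$$
Hence $f(t+\delta)-f(t)\le\beta\delta+o(\delta)$. Letting $\beta$ decrease to $g(t)$, we get $f'\le g$ almost everywhere. It remains to integrate over $I$. ∎

## 7. Preliminary elements for the proof of Theorem 3.1

We first recall the supermultiplicativity of [8]. By the shuffle identity, the product of an iterated integral of order $n$ and one of order $m$ is a sum of $\binom{n+m}{n}$ iterated integrals of order $n+m$, in the same functionals. This gives:
$$
N_{n+m}\ge N_nN_m. \tag{7.1}
$$

Next, we map the path into a Hilbert space. The closed linear span of $\gamma(I)$ is separable. So there are $\phi_a\in B^*$, $a\ge1$, such that $\|v\|=\sup_a|\phi_a(v)|$ on this span. We write $\dot\gamma_a=\dot\gamma_{\phi_a}$. Since $\|\gamma(t)-\gamma(s)\|\le\int_s^t\sup_a|\dot\gamma_a|$, we have:
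$$
L\le\int_I\sup_a|\dot\gamma_a|. \tag{7.2}
$$
Let $H=\ell^2$, with norm $|\cdot|$, and set:
$$
x(t)=\big(2^{-a/2}\phi_a(\gamma(t))\big)_{a\ge1},\qquad\dot x(t)=\big(2^{-a/2}\dot\gamma_a(t)\big)_{a\ge1}.
$$
Then $\dot x$ is Bochner measurable, $|\dot x|\le L$ and $x(t)=\int_0^t\dot x$. Furthermore, $x(u)=x(v)$ if and only if $\gamma(u)=\gamma(v)$. In particular, the length $\ell=\int_I|\dot x|$ of $x$ is positive. The scalar product is a convex combination of product forms:
$$
\langle\dot x(s),\dot x(t)\rangle=\sum_{a\ge1}2^{-a}\,\dot\gamma_a(s)\,\dot\gamma_a(t). \tag{7.3}
$$

For $0\le s\le t\le1$, we define the entire function:
$$
F_{s,t}(\zeta)=1+\sum_{m\ge1}\zeta^{2m}\int_{s\le t_1\le\dots\le t_{2m}\le t}\ \prod_{k=1}^m\langle\dot x(t_{2k-1}),\dot x(t_{2k})\rangle\,dt_1\cdots dt_{2m}. \tag{7.4}
$$
Its properties come from the hyperbolic development of [12].

**Lemma 7.1.** *The following hold, where $\lambda>0$ in (ii), (iii) and (iv).*

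*(i) We have $F_{s,t}\in\mathcal E$, with $|F_{s,t}(\zeta)|\le\exp(|\operatorname{Re}\zeta|\int_s^t|\dot x|)$ and $F_{s,t}''(0)=|x(t)-x(s)|^2$.*

*(ii) The function $t\mapsto\lambda^{-1}\log F_{0,t}(\lambda)$ is $L$-Lipschitz.*

*(iii) For $u_0\le\dots\le u_m$, all functions being evaluated at $\lambda$:*
$$
\frac{F_{u_0,u_m}}{F_{0,u_0}F_{0,u_m}}\le m\sum_{k=1}^m\frac{F_{u_{k-1},u_k}}{F_{0,u_{k-1}}F_{0,u_k}}. \tag{7.5}
$$

*(iv) If $N_n=0$ for all odd $n$, then $F_{0,1}(\lambda)=1$.*

*Proof.* On $\mathbb R\oplus H$, set $e=(1,0)$ and $\eta(r,y)=(r,-y)$. For $v\in H$, set $A(v)(r,y)=(\langle v,y\rangle,rv)$. The operator $A(v)$ is self-adjoint with norm $|v|$, and it anticommutes with $\eta$. On the complexified space, let $M_{s,t}$ solve:
$$
\partial_tM_{s,t}=\zeta M_{s,t}A(\dot x(t)),\qquad M_{s,s}=\mathrm{Id}.
$$
These operators are invertible, and $M_{0,t}=M_{0,s}M_{s,t}$. Since $A(u)A(v)e=\langle u,v\rangle e$, Picard iteration shows that $F_{s,t}(\zeta)$ is the first component of $M_{s,t}e$.

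For a fixed vector $p$, the vector $p_t=M_{s,t}^*p$ satisfies:
$$
\partial_t|p_t|^2=2\operatorname{Re}(\zeta)\,\langle p_t,A(\dot x(t))p_t\rangle.
$$
This gives the bound in (i). The value of $F_{s,t}''(0)$ follows from the term $m=1$ of (7.4).

Now take $\zeta=\lambda$ real. By anticommutation, $M_{s,t}\eta M_{s,t}^*$ has zero derivative in $t$, so it equals $\eta$. By invertibility, $M_{s,t}^*\eta M_{s,t}=\eta$ as well. Both $M_{s,t}e$ and $M_{s,t}^*e$ are therefore of the form $(F_{s,t},y)$ with $F_{s,t}^2-|y|^2=1$. By continuity in $t$ we get $F_{s,t}\ge1$, which completes (i).

Write $M_{0,t}^*e=(F_{0,t},\tilde y_t)$. Then $\partial_tF_{0,t}=\lambda\langle\tilde y_t,\dot x(t)\rangle$ and $|\tilde y_t|\le F_{0,t}$. This proves (ii).

Write $M_{0,t}e=(F_{0,t},y_t)$ and $b_t=y_t/F_{0,t}$, so that $|b_t|<1$. For $s\le t$, we have:
$$
F_{s,t}=\langle\eta M_{0,s}e,M_{0,t}e\rangle=F_{0,s}F_{0,t}-\langle y_s,y_t\rangle.
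$$
It follows that:
$$
\frac{2F_{s,t}}{F_{0,s}F_{0,t}}=|b_s-b_t|^2+(1-|b_s|^2)+(1-|b_t|^2).
$$
The three terms are nonnegative, and $|b_{u_0}-b_{u_m}|^2\le m\sum_k|b_{u_{k-1}}-b_{u_k}|^2$. This proves (iii).

Finally, $y_1$ is the sum of the odd terms in the Picard series of $M_{0,1}e$. By (7.3), each of its coordinates is an absolutely convergent combination of numbers $Z_n(w)$ with $n$ odd. Under the assumption of (iv), we get $y_1=0$ and hence $F_{0,1}=1$. ∎

## 8. Proof of Theorem 3.1

We first compute the growth rate of the aggregate (7.4). We then deform it into an aggregate which adapts to the norm of $V$. The last step passes from a supremum over $n$ to a limit.

### 8.1. Rate of the quadratic aggregate

**Proposition 8.1.** *The function $h(t)=\sigma(F_{0,t})$ is nonnegative and Lipschitz, with $h(0)=0$. For $0\le u\le v\le1$, it satisfies:*
$$
|x(v)-x(u)|\le h(u)+h(v)-2\min_{[u,v]}h. \tag{8.1}
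$$
*If $\gamma$ is tree-reduced, then $\sigma(F_{0,1})=\ell$.*

*Proof.* The first assertions follow from Lemma 7.1 (i) and (ii).

Let $u=u_0\le\dots\le u_m=v$ be equally spaced. Then $F_{u_{k-1},u_k}(\lambda)\le e^{\lambda L/m}$, and (7.5) gives:
$$
\frac{F_{u,v}(\lambda)}{F_{0,u}(\lambda)F_{0,v}(\lambda)}\le\frac{m^2e^{\lambda L/m}}{\min_kF_{0,u_k}(\lambda)^2}.
$$
We apply $\lambda^{-1}\log$ to both sides. We let $\lambda\to+\infty$ along a sequence provided by Lemma 6.1 (ii) for the functions $F_{u,v},F_{0,u_0},\dots,F_{0,u_m}$. This yields:
$$
\sigma(F_{u,v})-h(u)-h(v)\le\frac Lm-2\min_{[u,v]}h.
$$
By Lemma 6.1 (i) and Lemma 7.1 (i), we have $|x(v)-x(u)|\le\sigma(F_{u,v})$. Letting $m\to\infty$ proves (8.1).

Assume now that $\gamma$ is tree-reduced, and suppose that $h(u)>h(v)$ for some $u<v$. Put $c=h(v)$. Since $h(0)=0\le c$, there is a last time $s<u$ and a first time $t>u$ at which $h=c$. The function $h-c$ is nonnegative on $[s,t]$ and vanishes at both ends. By (8.1), it satisfies the implication of Definition 2.1 for $x$, and hence for $\gamma$. Thus $\gamma$ is tree-like on $[s,t]$, a contradiction.

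So $h$ is nondecreasing, and (8.1) becomes $|x(v)-x(u)|\le h(v)-h(u)$. Summing over partitions of $I$ gives $\ell\le h(1)$. The reverse inequality follows from Lemma 7.1 (i). ∎

### 8.2. Adaptation by aggregation

Set $\rho=\sup_{n\ge1}N_n^{1/n}$, so that $\rho\le L$ by (2.1).

**Proposition 8.2.** *If $\gamma$ is tree-reduced, then $\rho=L$.*

*Proof.* Fix an integer $J\ge1$ and an even integer $K\ge4$. We define two bounded $K$-linear forms on $H$:
$$
Q(v_1,\dots,v_K)=\prod_{k=1}^{K/2}\langle v_{2k-1},v_{2k}\rangle,\qquad P(v_1,\dots,v_K)=\frac1J\sum_{a=1}^J\prod_{k=1}^K2^{a/2}(v_k)_a.
$$
For $z\in\mathbb C$, let $T_z=Q+zP$. For $\lambda>0$, set:
$$
G_z(\lambda)=1+\sum_{m\ge1}\lambda^{Km}\int_{\triangle_{Km}}\prod_{k=0}^{m-1}T_z\big(\dot x(t_{kK+1}),\dots,\dot x(t_{kK+K})\big)\,dt.
$$
We write $T[v]=T(v,\dots,v)$ for a $K$-linear form $T$. Then $Q[v]=|v|^K$ and $0\le P[v]\le C|v|^K$, with $C=2^{JK/2}$.

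On the half-plane $\Omega=\{\operatorname{Re}z>-1/(2C)\}$, we thus have $\operatorname{Re}T_z[v]>0$ for $v\ne0$. Using the principal root, with $0^{1/K}=0$, we define the univariate integral:
$$
\Lambda(z)=\int_IT_z[\dot x(t)]^{1/K}\,dt.
$$
The function $\Lambda$ is holomorphic on $\Omega$, and $\Lambda(0)=\ell$.

*Step 1: bound by product forms.* Evaluated at $\dot x(t_1),\dots,\dot x(t_K)$, both $Q$ and $P$ are convex combinations of product forms $\prod_k\dot\gamma_{a_k}(t_k)$. For $Q$, this follows from (7.3). The $m$-th integrand in $G_z$ is therefore a combination of product forms whose coefficients have total modulus at most $(1+|z|)^m$. Each of these forms has an integral bounded by $\rho^{Km}/(Km)!$ in modulus. Hence $z\mapsto G_z(\lambda)$ is entire, and:
$$
|G_z(\lambda)|\le\exp\big(\lambda\rho\,(1+|z|)^{1/K}\big). \tag{8.2}
$$

*Step 2: bound by the univariate rate.* Fix $z\in\Omega$. Let $E_j$ be the space of bounded real-multilinear maps $H^j\to\mathbb C$, with $E_0=\mathbb C$. Let $E=E_0\oplus\dots\oplus E_{K-1}$. For $v\in H$, we define an operator $\mathcal A(v)$ on $E$ by:
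$$
\mathcal A(v)c=c\,T_z(v,\cdot)\in E_{K-1}\quad\text{for }c\in E_0,
$$
$$
\mathcal A(v)\omega=\omega(v,\cdot)\in E_{j-1}\quad\text{for }\omega\in E_j,\ j\ge1.
$$
The map $v\mapsto\mathcal A(v)$ is real-linear and bounded. Let $Y_\lambda$ be as in Lemma 6.2, with $B(t)=\mathcal A(\dot x(t))$. By Picard iteration, $G_z(\lambda)$ is the $E_0$-component of $Y_\lambda(1)$ applied to $1\in E_0$.

For $\omega\in E_j$, we have $\mathcal A(v)^K\omega=\omega(v,\dots,v)\,T_z(v,\dots,v,\cdot)$, where $v$ fills the first $K-j$ arguments of $T_z$. Hence:
$$
\mathcal A(v)^{2K}=T_z[v]\,\mathcal A(v)^K.
$$
Every nonzero spectral value of $\mathcal A(v)$ is thus a $K$-th root of $T_z[v]$. The principal root has the largest real part among these roots, and this real part is nonnegative. Lemma 6.2 gives:
$$
\limsup_{\lambda\to+\infty}\lambda^{-1}\log|G_z(\lambda)|\le\operatorname{Re}\Lambda(z)\qquad\text{for all }z\in\Omega. \tag{8.3}
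$$

*Step 3: equality at $z=0$.* The series $G_0$ consists of the terms of $F_{0,1}$ whose order is a multiple of $K$. Hence:
$$
G_0(\lambda)=\frac1K\sum_{k=0}^{K-1}F_{0,1}\big(e^{2\pi\mathrm ik/K}\lambda\big)=\frac2KF_{0,1}(\lambda)+O\big(e^{\lambda\ell\cos(2\pi/K)}\big),
$$
where we used evenness and Lemma 7.1 (i) for the second equality. Since $\ell>0$, Proposition 8.1 gives:
$$
\limsup_{\lambda\to+\infty}\lambda^{-1}\log|G_0(\lambda)|=\ell=\Lambda(0). \tag{8.4}
$$

*Step 4: propagation of the equality.* For $z\in\Omega$, set:
$$
U_\lambda(z)=\lambda^{-1}\log|G_z(\lambda)|-\operatorname{Re}\Lambda(z),\qquad W(z)=\rho\,(1+|z|)^{1/K}-\operatorname{Re}\Lambda(z).
$$
Each $U_\lambda$ is subharmonic or identically $-\infty$, and $W$ is continuous. By (8.2) and (8.3), we have $U_\lambda\le W$ and $\limsup_\lambda U_\lambda\le\min(0,W)$.

Let $\chi$ be a conformal map from the unit disc onto $\Omega$ with $\chi(0)=0$, and let $0<r<1$. We apply the sub-mean value inequality to $U_\lambda\circ\chi$, and then Fatou's lemma along a sequence realizing (8.4). We obtain:
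$$
0=\limsup_{\lambda\to+\infty}U_\lambda(0)\le\frac1{2\pi}\int_0^{2\pi}\min\big(0,W(\chi(re^{\mathrm i\alpha}))\big)\,d\alpha.
$$
Since $W$ is continuous and $r$ is arbitrary, $W\ge0$ on $\Omega$.

For real $z>0$, this implies:
$$
\rho\ge\frac{\Lambda(z)}{(1+z)^{1/K}}\ge\Big(\frac z{1+z}\Big)^{1/K}\int_I\Big(\frac1J\sum_{a=1}^J\dot\gamma_a^K\Big)^{1/K}\ge\Big(\frac z{J(1+z)}\Big)^{1/K}\int_I\max_{a\le J}|\dot\gamma_a|.
$$
We take $z=1$, let $K\to\infty$ and then let $J\to\infty$. By monotone convergence and (7.2), we get $\rho\ge L$. ∎

### 8.3. Proof of Theorem 3.1

By (7.1) and Proposition 8.2, the set $\mathcal N=\{n\ge1:N_n>0\}$ is nonempty and stable under addition. We check that its greatest common divisor $p$ equals $1$. This is the non-vanishing property of [2], which here follows quickly from Proposition 8.1.

If $p=2$, Lemma 7.1 (iv) gives $\sigma(F_{0,1})=0$. If $p\ge3$, then by (7.3) the Taylor series of $F_{0,1}$ contains only orders divisible by $p$. Thus $F_{0,1}(\lambda)=F_{0,1}(e^{2\pi\mathrm i/p}\lambda)$, and Lemma 7.1 (i) gives $\sigma(F_{0,1})\le\ell\,|\cos(2\pi/p)|$. Both cases contradict $\sigma(F_{0,1})=\ell>0$.

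Hence $\mathcal N$ contains every integer $n\ge n_0$, for some $n_0$. Fix $m\in\mathcal N$, and write $n\ge n_0$ as $n=km+r$ with $n_0\le r<n_0+m$. By (7.1), we have $N_n\ge N_m^kN_r$. It follows that $\liminf_nN_n^{1/n}\ge N_m^{1/m}$. Taking the supremum over $m$, we obtain:
$$
\liminf_{n\to\infty}N_n^{1/n}\ge\rho=L.
$$
Together with (2.1), this proves the theorem. ∎

## 9. Proof of Theorem 4.2

### 9.1. Proof of Lemma 4.1

With $t_0=0$, summation by parts gives:
$$
\sum_j\theta_j(\gamma(t_j))=\sum_j\Theta_j\big(\gamma(t_j)-\gamma(t_{j-1})\big).
$$
Moreover, $\Theta_j(\gamma(t_j)-\gamma(t_{j-1}))^k/k!$ is the iterated integral of order $k$ of $\Theta_j\circ\gamma$ over $[t_{j-1},t_j]$. Expanding the $n$ exponentials, whose series converge normally, gives (4.1).

For real $\theta,\theta',\xi$, the function $z\mapsto Z_n(w,(1-z)\theta+z\theta'+\mathrm i\xi)$ is entire and bounded on the strip $0\le\operatorname{Re}z\le1$. Its modulus is at most $e^{\psi(\theta)}$ on the left boundary and at most $e^{\psi(\theta')}$ on the right boundary. We apply the three lines theorem and take the supremum over $\xi$. This gives, for $0<r<1$:
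$$
\psi((1-r)\theta+r\theta')\le(1-r)\psi(\theta)+r\psi(\theta').
$$
We also have $\psi(\theta)\le n\log L+L\sum_j\|\theta_j\|$ and $\psi(0)\ge\log|Z_n(w)|>-\infty$. Taking $\theta'=-\theta$ and $r=1/2$ shows that $\psi$ is finite. A finite convex function which is bounded above on balls is continuous. ∎

### 9.2. Proof of Theorem 4.2

By [16], a Beta$(\alpha,\beta)$ variable $X$ satisfies $\log\mathbb E\,e^{s(X-\mathbb EX)}\le s^2/(8(\alpha+\beta+1))$ for all real $s$. Let $\phi\in B^*$. Since $\phi\circ\gamma$ is $L$-Lipschitz, we get:
$$
\int_Ie^{s\,\phi(\gamma(t)-\gamma(\tau_j))}\,q_j(dt)\le\int_Ie^{|s|L|t-\tau_j|}\,q_j(dt)\le2e^{s^2L^2/(8n)}. \tag{9.1}
$$
Take $s>0$, and let $\theta$ have $j$-th component $s\phi$ and all other components zero. The product form is bounded by $L^n$ in modulus, so (9.1) gives:
$$
\psi(\theta)\le\log(2L^n)+s\,\phi(\gamma(\tau_j))+\frac{s^2L^2}{8n}.
$$
Combining this with (4.2) and $\psi(0)\ge\log|Z_n(w)|$, we obtain:
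$$
\hat\gamma_j(\phi)-\phi(\gamma(\tau_j))\le\frac{D_n(w)}s+\frac{sL^2}{8n}.
$$
Minimizing over $s$ and taking the supremum over $\phi\in B^*$ proves (4.3).

If $\gamma$ is tree-reduced, Theorem 3.1 gives $N_n>0$ for large $n$, and $D_n(w^n)\le\log(4L^n/N_n)=o(n)$. ∎

### 9.3. Proof of Proposition 4.3

Take $\theta$ as in Section 9.2, and identify the coefficients of $s^m$ in (4.1). This shows that the integral of the product form against $\phi(\gamma(t_j))^m$ is a linear function of $S_{n+m}$. The first assertion follows, since the weight in $c_k$ is a polynomial of degree at most $n$ in $\phi(\gamma(t_j))$.

Let $T$ have distribution $q_j$. Given $T$, let $X$ be binomial with parameters $n$ and $b(T)$. Then $|c_k|\le L^n\,\mathbb P(X=k)$. Set $\delta_k=R(2k/n-1)-\phi(\gamma(\tau_j))$. Hoeffding's lemma, applied conditionally on $T$, and (9.1) give, for all real $s$:
$$
\mathbb E\,e^{s\delta_X}\le2\exp\Big(\frac{s^2R^2}{2n}+\frac{s^2L^2}{8n}\Big)\le2\exp\Big(\frac{5s^2R^2}{8n}\Big).
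$$
Optimizing over $s$, we get $\mathbb P(X=k)\le2\exp(-2n\delta_k^2/(5R^2))$. On the other hand, $\sum_kc_k=Z_n(w)$. Therefore:
$$
\frac{|Z_n(w)|}{n+1}\le|c_{\hat k}|\le2L^n\exp\Big(-\frac{2n\,\delta_{\hat k}^2}{5R^2}\Big).
$$
Taking logarithms gives the stated bound. ∎
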